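# There is no generic amenable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism class is meager in the space of countably infinite amenable groups. This is one case of a dichotomy. Consider the effectively defined Polish classes of countable groups that contain the finite groups and are closed under subgroups, quotients, extensions and increasing unions. Among them, only the class of locally finite groups has a comeager isomorphism class.

We also prove an amenable counterpart of the Macintyre–Neumann–Simmons theorem: a finitely generated amenable group embeds into comeager many amenable groups if and only if its word problem is hyperarithmetic. Finally, we show that the universal theories of amenable groups, of periodic groups and of groups without free subgroups are $\Pi^1_1$-complete.

## 1. Introduction

**Motivation.** If a space of groups has a comeager isomorphism class, then all of its generic properties can be read off from one group. Elekes, Gehér, Kátay, Keleti, Kocsis and Pálfy [7] look for such classes among discrete and compact groups. Goldbring, Kunnawalkam Elayavalli and Lodha [9, Question 1.0.1(2)] ask when one exists among the countable groups with a prescribed property, such as amenability or the absence of free subgroups. The following is known.

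- There is a comeager class among locally finite groups (that of Hall's universal group [10]), among abelian groups (see [7]), among $c$-step nilpotent groups of odd prime exponent $p>c$ [12], and among torsion-free $c$-step nilpotent groups [6].
- There is none among all groups or among left-orderable groups [9], and none in Burnside varieties of large odd exponent [12].
- A finitely generated group embeds into comeager many countable groups if and only if its word problem is solvable [7]. This is a category version of the theorem of Macintyre, Neumann and Simmons.

The negative results above concern classes with a computably enumerable (c.e.) set of universal axioms. Amenable groups, periodic groups and groups without free subgroups are not classes of this kind, and to our knowledge the question was open for all three.

**Setup and goals.** As in [7], let $\mathbb N=\{1,2,\dots\}$, and let $\mathcal G\subseteq\mathbb N^{\mathbb N\times\mathbb N}$ be the Polish space of group multiplication tables with identity element $1$. For an isomorphism-closed class $\mathcal K$ of countable groups, let $\mathcal G_{\mathcal K}$ be the subspace of tables of groups in $\mathcal K$.

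**Definition 1.1.** The class $\mathcal K$ is **admissible** if:

- (A1) it contains all finite groups and is closed under subgroups, extensions and unions of increasing sequences;
- (A2) it does not contain the free group $F_2$;
- (A3) the set $\mathcal G_{\mathcal K}$ is $G_\delta$ and (lightface) $\Sigma^1_1$.

Condition (A3) holds whenever $\mathcal K$ is defined by a computable $\forall\exists$ condition on the table, such as Følner's criterion. Thus the classes of amenable groups, groups without $F_2$, periodic groups, periodic amenable groups and locally finite groups are admissible. If $\mathcal K$ satisfies (A1) and is closed under quotients, then (A2) excludes only the class of all countable groups, which is treated in [9].

Our goal is to answer the question for every admissible class, and to describe the generic subgroups.

**Main results and the organization of the paper.**

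**Theorem A.** *For an admissible class $\mathcal K$, exactly one of the following holds.*

1. *$\mathcal K$ is the class of countable locally finite groups, and the isomorphism class of Hall's universal group is comeager in $\mathcal G_{\mathcal K}$.*
2. *For every countable group $\Gamma$, the set of $G\in\mathcal G_{\mathcal K}$ that embed into $\Gamma$ is meager. In particular, every isomorphism class is meager.*

A group $G\in\mathcal K$ is **existentially closed in $\mathcal K$** if every finite system of equations and inequations over $G$ that has a solution in an overgroup belonging to $\mathcal K$ has a solution in $G$.

**Theorem B.** *Let $\mathcal K$ be an admissible class containing $\mathbb Z$, for example the class of amenable groups. For a finitely generated $\Lambda\in\mathcal K$ the following are equivalent:*

1. *$\Lambda$ embeds into comeager many $G\in\mathcal G_{\mathcal K}$.*
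2. *$\Lambda$ embeds into every group that is existentially closed in $\mathcal K$.*
3. *The word problem of $\Lambda$ is hyperarithmetic.*

The universal theory of finite groups is undecidable by Slobodskoi [20]. That of amenable groups is undecidable because of Kharlampovich's finitely presented solvable group with unsolvable word problem [13]. We find the exact complexity of the latter theory, which is far greater.

**Theorem C.** *If an admissible class contains an infinite finitely generated group, then its universal theory is $\Pi^1_1$-complete.*

Consequently, the groups locally embeddable into amenable groups have no c.e., or even hyperarithmetic, set of first-order axioms.

Følner functions can grow arbitrarily fast [8], but those of recursively presented amenable groups have computable upper bounds [5]. We show that finitely many relations and one inequation can force extremely fast growth. This is an amenable analogue of Miller's group, whose nontrivial quotients all have unsolvable word problem [16].

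**Corollary D.** *There are a finitely presented group $P$ and an element $p\in P$ with the following properties. The element $p$ survives in some amenable quotient of $P$. No such quotient has a hyperarithmetic word problem or a hyperarithmetic upper bound for its Følner function.*

The idea is to use the absence of free subgroups as an existential quantifier over functions. In a group without $F_2$, every pair of elements satisfies a relation. The lengths of these relations define a function $\mathbb N\to\mathbb N$, which can grow arbitrarily fast. We construct a finite system saying that this function bounds a branch of a given computable tree.

Section 2 contains preliminaries. In Section 3 we construct this system and prove Theorems A and C and Corollary D. In Section 4 we prove Theorem B, using a form of Higman's embedding theorem [11] that applies to all quotients of a recursively presented group at once.

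## 2. Preliminaries

### 2.1. Group theory

We write $\mathbb N_0=\mathbb N\cup\{0\}$, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Longer commutators are left-normed. The free group on a finite tuple $\bar x$ is $F(\bar x)$.

A set $W\subseteq F(\bar x)$ **vanishes** at a tuple $\bar a$ of group elements if $w(\bar a)=1$ for all $w\in W$. The **type** of $\bar a$ is the set of all $w$ with $w(\bar a)=1$. A **system** is a finite set of equations and inequations without parameters. It is **solvable in $\mathcal K$** if it has a solution in some member of $\mathcal K$.

If $\Delta$ acts on a set $\Omega$ on the right, then $B\operatorname{Wr}_\Omega\Delta$ denotes $B^\Omega\rtimes\Delta$, where $f^\delta(\omega\delta)=f(\omega)$. Thus $\delta f\delta^{-1}$ is the function $\omega\mapsto f(\omega\delta)$.

**Lemma 2.1.** *Let $f_1,\dots,f_n\in B^\Omega$, and let $N$ be the group generated by their $\Delta$-conjugates. Suppose that for each finite $D\subseteq\Delta$ the tuples*
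$$(f_i(\omega\delta))_{i\le n,\ \delta\in D}\qquad(\omega\in\Omega)$$
*have only finitely many types. Then every finitely generated subgroup of $N$ embeds into a finite power of $B$. In particular, if $\mathcal K$ satisfies (A1) and $B,\Delta\in\mathcal K$, then $N\rtimes\Delta\in\mathcal K$.*

*Proof.* Given $D$, choose one point $\omega$ for each type. Evaluation at these finitely many points is injective on $\langle\delta f_i\delta^{-1}: i\le n,\ \delta\in D\rangle$. ∎

### 2.2. Baire category

Let $\mathcal K$ be admissible. The arguments of this subsection are standard; compare [7, 9, 12, 14].

Let $\Psi(y_1,\dots,y_k)$ be a system that includes $y_1=1$ and $y_i\ne y_j$ for all $i\ne j$. Write $[\Psi]$ for the set of $G\in\mathcal G_{\mathcal K}$ in which $(1,\dots,k)$ solves $\Psi$. These sets form a clopen basis. Any solution of $\Psi$ in a member of $\mathcal K$ gives a point of $[\Psi]$: take the direct product with an infinite member of $\mathcal K$, and enumerate it so that the solution comes first. We call this *relabelling*.

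**Lemma 2.2.** *The groups that are existentially closed in $\mathcal K$ form a comeager subset of $\mathcal G_{\mathcal K}$. Each of them contains a solution of every system that is solvable in $\mathcal K$.*

*Proof.* Fix a finite system $\Sigma$ with parameters from $\mathbb N$. Consider a nonempty basic set $[\Psi]$ whose tuple $(1,\dots,k)$ contains these parameters, and identify them with the corresponding variables. If $\Psi\cup\Sigma$ is solvable in $\mathcal K$, then by relabelling $\Sigma$ has a solution throughout a nonempty open subset of $[\Psi]$. Otherwise no member of $[\Psi]$ has an overgroup in $\mathcal K$ solving $\Sigma$. So the requirement for $\Sigma$ holds on a dense open set, and there are only countably many $\Sigma$.

For the second statement, if a system has a solution in $G'\in\mathcal K$, then it has one in the overgroup $G\times G'$ of $G$. ∎

**Definition 2.3.** A group $\Lambda=\langle\bar a\rangle$ is **isolated in $\mathcal K$** if there is a system $\Sigma(\bar x,\bar y)$, solvable in $\mathcal K$, such that $\bar x$ has the type of $\bar a$ in every solution in a member of $\mathcal K$.

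Let $\mathcal E_\Lambda$ be the set of $G\in\mathcal G_{\mathcal K}$ into which $\Lambda$ embeds.

**Lemma 2.4.** *For a finitely generated group $\Lambda=\langle\bar a\rangle$ the following are equivalent:*

1. *$\mathcal E_\Lambda$ is nonmeager.*
2. *$\Lambda$ is isolated in $\mathcal K$.*
3. *$\Lambda$ embeds into every group that is existentially closed in $\mathcal K$.*
4. *$\mathcal E_\Lambda$ is comeager.*

*Proof.* The implications (2)⇒(3)⇒(4)⇒(1) follow from Lemma 2.2 and the Baire category theorem.

Assume (1). The set $\mathcal E_\Lambda$ is the countable union of the closed sets $C_{\bar n}$ of tables in which $\bar n$ has the type of $\bar a$. Hence some $C_{\bar n}$ contains a nonempty $[\Psi]$, and we may take $k\ge\max\bar n$. By relabelling, the system $\Psi\cup\{x_i=y_{n_i}\}_i$ witnesses (2). ∎

### 2.3. Computability

Trees are subtrees of $\mathbb N^{<\mathbb N}$, and branches are infinite. We use the following classical facts; see [19].

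- (F1) A subset of $\mathbb N$ is hyperarithmetic if and only if both it and its complement are $\Sigma^1_1$. The hyperarithmetic sets are closed under Turing reducibility and the Turing jump.
- (F2) There is a uniformly computable sequence of trees $T_n$ such that $\{n: T_n\text{ has a branch}\}$ is $\Sigma^1_1$-complete.
- (F3) Some computable tree has a branch but no hyperarithmetic branch.
- (F4) Every $\Sigma^1_1$ subset of $2^{\mathbb N}$ is the projection of the set of branches of a computable tree on $2\times\mathbb N$.

If a computable tree has a branch bounded by $f$, then the leftmost such branch is computable from the jump of $f$. So the tree in (F3) has no branch with a hyperarithmetic bound.

**Lemma 2.5.** *Let $\mathcal K$ be admissible. The set of systems solvable in $\mathcal K$ is $\Sigma^1_1$. Every group isolated in $\mathcal K$ has a hyperarithmetic word problem.*

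*Proof.* A system is solvable in $\mathcal K$ exactly when some table in $\mathcal G_{\mathcal K}$ contains a solution. This is a $\Sigma^1_1$ condition by (A3).

Suppose $\Sigma$ isolates $\langle\bar a\rangle$. Then $w(\bar a)=1$ if and only if $\Sigma\cup\{w=1\}$ is solvable in $\mathcal K$, and $w(\bar a)\neq1$ if and only if $\Sigma\cup\{w\ne1\}$ is. Apply (F1). ∎

## 3. Isomorphism classes

### 3.1. Enforcing inequations

Let $\mathcal W$ be a family of finite subsets of $F(\bar x)$. A tuple **avoids** $\mathcal W$ if no member of $\mathcal W$ vanishes at it.

**Theorem 3.1.** *Fix an infinite finitely generated group $H$. From an index of a c.e. family $\mathcal W$ one can compute a number $k$ and a system $\Sigma(\bar x,\bar y)$ with exactly one inequation such that:*

1. *If $(\bar a,\bar b)$ solves $\Sigma$ in any group, then $\bar a$ avoids $\mathcal W$.*
2. *If $\bar a$ avoids $\mathcal W$ and $\Lambda=\langle\bar a\rangle$, then $\Sigma(\bar a,\bar y)$ has a solution in a countable overgroup of $\Lambda$ that is (locally finite)-by-$(\Lambda\times H^k)^3$.*

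The use of counter machines in problems of this kind goes back to [13, 20], and the use of triangular matrices to obtain commutation relations follows Abels [2]. Here the machine also has a register in an arbitrary group, and its counters move along a ray in $H$.

*Proof.* **The machine.** We use nondeterministic machines with finitely many states, $k$ counters and a register holding an element of a group $\langle\bar a\rangle$. A configuration is a triple $(q,g,\bar n)$, where $q$ is a state, $g\in\langle\bar a\rangle$ and $\bar n\in\mathbb N_0^k$. An instruction leads from a state $q$ to a state $q'$ and does one of five things:

- multiply $g$ on the left by $a_i^{\pm1}$;
- increase $n_j$ by one;
- decrease $n_j$ by one, provided $n_j>0$;
- change nothing, provided $n_j=0$;
- change nothing, provided $g=1$.

The machine *accepts* $\bar a$ if it can reach the state stop from $(\mathrm{start},1,\bar0)$.

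Counter machines compute all partial computable functions [17]. So we can effectively build a machine that guesses a position in the enumeration of $\mathcal W$ and computes the set $W$ listed there. For each $w\in W$ in turn, it multiplies the register by $w(\bar a)$, letter by letter, and tests whether $g=1$. It then stops. This machine accepts $\bar a$ if and only if $\bar a$ does not avoid $\mathcal W$.

**The ring relations.** Let $S$ be a finite symmetric generating set of $H$. Introduce symbols $e$, $\chi$, $p_q$ for each state $q$, and $\pi_{s,j}$ for $s\in S$ and $j\le k$. Let $\Phi$ be the free group on the letters $x_i$, letters $s_j$ ($s\in S$, $j\le k$), and one letter $y_\pi$ for each of the symbols $\pi$ just introduced. In $\mathbb Z\Phi$, let the symbol $\pi$ stand for $y_\pi-1$, and put
$$t_j=\sum_{s\in S}s_j\pi_{s,j},\qquad t_j^*=\sum_{s\in S}\pi_{s,j}s_j^{-1}.$$
The *operators* of the five kinds of instruction are, respectively,
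$$x_i^{\pm1},\qquad t_j,\qquad t_j^*,\qquad 1-t_jt_j^*,\qquad\chi .$$
Consider the following finitely many relations.

- (R1) The $x_i$ and $\chi$ commute with all $t_j,t_j^*$. For $j\ne j'$, both $t_j$ and $t_j^*$ commute with $t_{j'}$ and $t_{j'}^*$.
- (R2) $t_j^*t_jt_j=t_j$, $\ t_j^*t_je=e$, $\ t_j^*e=0$ and $\chi e=e$.
- (R3) $p_{\rm start}e=e$, $\ p_{\rm stop}=0$, and $p_{q'}\,o\,p_q=o\,p_q$ for each instruction from $q$ to $q'$ with operator $o$.

**Claim 1.** If (R1)–(R3) hold in a quotient ring of $\mathbb Z\Phi$ in which $e\ne0$, then the image of $\bar x$ in its unit group avoids $\mathcal W$.

Run the machine on the image of $\bar x$, and put $v(g,\bar n)=g\,t_1^{n_1}\cdots t_k^{n_k}e$. By (R2), $t_j^*t_j^{n+1}e=t_j^ne$ for all $n\ge0$. With (R1), this shows that $e$ is a left multiple of $v(g,\bar n)$, so $v(g,\bar n)\ne0$.

If an instruction with operator $o$ leads from $(q,g,\bar n)$ to $(q',g',\bar n')$, then (R1) and (R2) give $o\,v(g,\bar n)=v(g',\bar n')$. By (R3) and induction, $p_qv(g,\bar n)=v(g,\bar n)$ for every reachable configuration $(q,g,\bar n)$. Since $p_{\rm stop}=0$, the machine does not accept. This proves Claim 1.

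**Claim 2.** Suppose $\bar a$ avoids $\mathcal W$, and let $V$ be the $\mathbb F_3$-vector space with basis $\Lambda\times H^k$. There is a representation of $\Phi$ on $V$ in which (R1)–(R3) hold, $e\ne0$, and $x_i$ is left translation by $a_i$. Its image $\Gamma$ is (elementary abelian)-by-$(\Lambda\times H^k)$.

Since $H$ is infinite, there are distinct elements $h_0=1,h_1,h_2,\dots$ with $h_{n+1}h_n^{-1}\in S$. Let $s_j$ act as left translation by $s$ in the $j$th copy of $H$. Let the symbols act as the coordinate projections onto the following sets of basis vectors:

- $e$: the identity element alone;
- $\chi$: the set $\{1\}\times H^k$;
- $\pi_{s,j}$: the elements whose $j$th $H$-coordinate is some $h_n$ with $sh_n=h_{n+1}$;
- $p_q$: the elements $(g,h_{n_1},\dots,h_{n_k})$ such that $(q,g,\bar n)$ is reachable on $\bar a$.

Each $y_\pi=1+\pi$ is then diagonal with entries $\pm1$. So we have a representation of $\Phi$, and its image has the stated form.

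In the $j$th coordinate, $t_j$ sends $h_n$ to $h_{n+1}$ and kills all other elements of $H$. Likewise $t_j^*$ sends $h_{n+1}$ to $h_n$ and kills all other elements. This gives (R1) and (R2). The operator of an instruction sends the basis vector of a reachable configuration to that of its successor, or to $0$ if the instruction does not apply. Since stop is not reachable, (R3) holds. This proves Claim 2.

**The system.** The variables are $\alpha$, $\beta$, and three copies $u^{(1)},u^{(2)},u^{(3)}$ of each free generator $u$ of $\Phi$, where $x_i^{(1)}=x_i$. For $g\in\Phi$, let $g^{(l)}$ be the corresponding word in the $l$th copy. Put $z=[\alpha,\beta]$. For $r=\sum r_gg\in\mathbb Z\Phi$ put
$$r\cdot z=\prod_g g^{(1)}z^{r_g}(g^{(1)})^{-1},$$
with the factors in any fixed order. The system $\Sigma$ says:

- Variables from different copies commute.
- $\alpha$ commutes with every $u^{(1)}u^{(2)}$, and $\beta$ commutes with every $u^{(1)}$.
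- $z$ commutes with $\alpha$, $\beta$, every $u^{(2)}$ and every $u^{(1)}u^{(3)}$.
- $(r-r')\cdot z=1$ for each relation $r=r'$ in (R1)–(R3).
- $e\cdot z\ne1$.

To prove (1), take any solution and any $g\in\Phi$. The element $\alpha$ commutes with $g^{(1)}g^{(2)}$, so $\alpha^{g^{(1)}}=\alpha^{(g^{(2)})^{-1}}$ commutes with $z$. Hence $z^{g^{(1)}}=[\alpha^{g^{(1)}},\beta]$ commutes with $z$. The conjugates $z^{g^{(1)}}$ therefore generate an abelian group, which is a cyclic left $\mathbb Z\Phi$-module.

Let $I$ be the annihilator of $z$. Conjugation by $g^{(3)}$ commutes with the module action, and $z^{g^{(3)}}=g\cdot z$. Thus $Ig\subseteq I$, and $I$ is a two-sided ideal. Claim 1 applies to $\mathbb Z\Phi/I$. Since $w(\bar a)=1$ implies $w-1\in I$, the tuple $\bar a$ avoids $\mathcal W$.

To prove (2), let $A$ be the $\mathbb F_3$-span of the group $\Gamma$ from Claim 2. Let $G$ be the group of upper triangular $3\times3$ matrices over $A$ with diagonal entries in $\Gamma$. Interpret $u^{(l)}$ as the diagonal matrix with the image of $u$ in position $l$ and $1$ elsewhere. Let $\alpha$ and $\beta$ be the elementary matrices $E_{12}(1)$ and $E_{23}(1)$.

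Then $r\cdot z=E_{13}(r)$, so $\Sigma$ holds. The tuple $\bar x$ has the type of $\bar a$. The unitriangular subgroup is nilpotent and periodic, hence locally finite, and the quotient by it is $\Gamma^3$. So $G$ has the required form. ∎

### 3.2. The girth function

**Definition 3.2.** For a tuple $\bar a$ and $n\in\mathbb N$, let $\gamma_{\bar a}(n)$ be the least $N$ with the following property: for all $u,v\in F(\bar x)$ of length at most $40n^2$, there is a nontrivial $w\in F_2$ of length at most $N$ with $w(u(\bar a),v(\bar a))=1$. If there is no such $N$, put $\gamma_{\bar a}(n)=\infty$.

If $\langle\bar a\rangle$ does not contain $F_2$, then $\gamma_{\bar a}$ is finite-valued and computable from the word problem of $\langle\bar a\rangle$.

Let $f\in\mathbb N^n$. For each $i\le n$ and each pair $u,v\in F(\bar x)$ of length at most $40i^2$, choose a nontrivial $w\in F_2$ of length at most $f(i)$. We call the resulting finite set of words $w(u,v)$ a **certificate** for $f$. Each $f$ has finitely many certificates, and they can be computed from $f$. By definition,
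$$\gamma_{\bar a}|_n\le f\iff\text{some certificate for $f$ vanishes at }\bar a,\tag{3.1}$$
where sequences are compared coordinatewise.

The next lemma uses the sparse functions of B. H. Neumann and H. Neumann [18].

**Lemma 3.3.** *Let $H$ be an infinite group with $d-1$ generators, and let $\xi\in\mathbb N^{\mathbb N}$. There is a $d$-tuple $\bar a$ that generates a (locally finite)-by-$H$ group and satisfies $\gamma_{\bar a}\ge\xi$.*

*Proof.* In the free product of three groups of order two, with generators $b,b',b''$, the elements $bb'$ and $bb''$ freely generate a free group. The free product is residually finite. Hence for each $n$ there are a finite group $L_n$ and elements $b_{3n},b_{3n-1},b_{3n-2}\in L_n$ of order at most two such that $b_{3n}b_{3n-1}$ and $b_{3n}b_{3n-2}$ satisfy no nontrivial relation of length at most $\xi(n)$. Put $L=\bigoplus_nL_n$.

Choose $h_j\in H$ of word length exactly $j^2$. Define $\varphi:H\to L$ by $\varphi(h_j)=b_j$, and $\varphi=1$ elsewhere. Let $\bar a$ consist of $\varphi$ and the generators of $H$, inside $L\operatorname{Wr}_HH$.

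Let $D\subseteq H$ be finite. If $\omega\delta=h_i$ and $\omega\delta'=h_j$ for distinct $\delta,\delta'\in D$, then $i\neq j$ and
$$i+j\le|i^2-j^2|\le|\delta^{-1}\delta'|.$$
This happens for only finitely many $\omega$. For every other $\omega$, the tuple $(\varphi(\omega\delta))_{\delta\in D}$ has at most one nontrivial entry, and that entry has order two. By Lemma 2.1, $\langle\bar a\rangle$ is (locally finite)-by-$H$.

The function $\varphi_j=h_j\varphi h_j^{-1}$ has word length at most $2j^2+1$ and takes the value $b_j$ at $1$. So $\varphi_{3n}\varphi_{3n-1}$ and $\varphi_{3n}\varphi_{3n-2}$ have length at most $40n^2$, and they satisfy no nontrivial relation of length at most $\xi(n)$. ∎

For a tree $T$ and $f\in\mathbb N^n$, let $T[f]$ be the finite set of nodes $\nu\in T$ of length $n$ with $\nu\le f$.

**Proposition 3.4.** *Let $\mathcal K$ satisfy (A1) and contain an infinite finitely generated group $H$. From an index of a computable tree $T$ one can compute a system $\Sigma_T(\bar x,\bar y)$ with exactly one inequation such that:*

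1. *If $T$ has a branch, then $\Sigma_T$ is solvable in $\mathcal K$.*
2. *If $(\bar a,\bar b)$ solves $\Sigma_T$ in a group without $F_2$, then $T$ has a branch bounded by $\gamma_{\bar a}$.*

*Proof.* Let $\bar x$ have the length $d$ from Lemma 3.3. Let $\mathcal W$ consist of all certificates for all $f$ with $T[f]=\emptyset$, and let $\Sigma_T$ be the system given by Theorem 3.1.

Suppose $\xi$ is a branch of $T$, and take $\bar a$ from Lemma 3.3. If a certificate for $f\in\mathbb N^n$ vanishes at $\bar a$, then $\xi|_n\in T[f]$ by (3.1). So $\bar a$ avoids $\mathcal W$. The group provided by Theorem 3.1(2) belongs to $\mathcal K$ by (A1).

In the situation of (2), the tuple $\bar a$ avoids $\mathcal W$ and $\gamma_{\bar a}$ is finite-valued. By (3.1), $T[\gamma_{\bar a}|_n]\ne\emptyset$ for all $n$. König's lemma gives the required branch. ∎

### 3.3. The dichotomy and its consequences

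*Proof of Theorem A.* If all members of $\mathcal K$ are locally finite, then by (A1) $\mathcal K$ is the class of all countable locally finite groups. Hall's group is the only group that is existentially closed in this class [10, 15], so (1) follows from Lemma 2.2.

Otherwise $\mathcal K$ contains an infinite finitely generated group. Let $T$ be the tree from (F3). By Proposition 3.4(1) and Lemma 2.2, comeager many $G\in\mathcal G_{\mathcal K}$ contain a solution $(\bar a,\bar b)$ of $\Sigma_T$. By Proposition 3.4(2), $\gamma_{\bar a}$ bounds a branch of $T$, so it is not hyperarithmetic. Thus comeager many $G$ have a finitely generated subgroup whose word problem is not hyperarithmetic.

Suppose such a $G$ embeds into $\Gamma$. Then $G\in\mathcal E_\Lambda$ for some finitely generated $\Lambda\le\Gamma$ whose word problem is not hyperarithmetic. There are only countably many such $\Lambda$, and each $\mathcal E_\Lambda$ is meager by Lemmas 2.4 and 2.5. This proves (2). The two alternatives exclude each other by the Baire category theorem. ∎

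*Proof of Theorem C.* The negation of a universal sentence says that one of finitely many systems has a solution. So the universal theory is $\Pi^1_1$ by Lemma 2.5. For the trees in (F2), Proposition 3.4 shows that $T_n$ has no branch if and only if the universal sentence "$\Sigma_{T_n}$ has no solution" holds throughout the class. ∎

*Proof of Corollary D.* Apply Proposition 3.4 to the class of amenable groups, with $H=\mathbb Z$ and the tree $T$ from (F3). Let $P$ be presented by the equations of $\Sigma_T$, and let $p\ne1$ be its inequation. Then $p$ survives in an amenable quotient.

Let $Q$ be any such quotient, and let $\bar a$ be the image of $\bar x$. The function $\gamma_{\bar a}$ bounds a branch of $T$, so it has no hyperarithmetic upper bound. In particular, the word problem of $Q$ is not hyperarithmetic.

The Følner function $\operatorname{Fol}(m)$ is the least size of a nonempty finite $Y\subseteq Q$ with $|Ys\setminus Y|\le|Y|/m$ for every generator $s$. Take such a $Y$ for $m=80n^2$, and let $u,v\in Q$ have length at most $40n^2$. Then $|Yu\setminus Y|$ and $|Yv\setminus Y|$ are at most $|Y|/2$.

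The labelled multigraph on $Y$ with edges $y\to yu$ and $y\to yv$ therefore has at least $|Y|$ edges. So it has a cycle of length at most $|Y|$, whose label is a nontrivial reduced relation between $u$ and $v$. Hence $\gamma_{\bar a}(n)\le\operatorname{Fol}(80n^2)$, and $\operatorname{Fol}$ has no hyperarithmetic upper bound. ∎

**Remark 3.5.** For $H=\mathbb Z$, the solutions constructed above lie in (locally finite)-by-abelian groups. So the universal theory is $\Pi^1_1$-hard for every class of groups without $F_2$ that contains these groups, for example the class of elementary amenable groups.

**Remark 3.6.** The conclusions of Theorem A(2) and Theorem C also hold for torsion-free amenable groups and for left-orderable amenable groups. Replace $\mathbb F_3$ by $\mathbb Q$ in Theorem 3.1, so that the $y_\pi$ have diagonal entries $1$ and $2$. In Lemma 3.3, let $b_{3n},b_{3n-1},b_{3n-2}$ freely generate a free nilpotent group $L_n$ of large class. With $H=\mathbb Z$, the resulting groups are built from torsion-free locally nilpotent groups by finitely many extensions. Lemmas 2.2, 2.4 and 2.5 still apply, since they use only (A3), finite direct products and an infinite member of the class.

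## 4. Subgroups

Throughout this section, $\mathcal K$ is admissible and $\mathbb Z\in\mathcal K$. In particular, $\mathcal K$ contains all countable solvable groups. We write $Z_l(L)$ for the $l$th term of the upper central series of $L$, with $Z_0(L)=1$.

**Definition 4.1.** Let $R\subseteq F(\bar x)$. A finite system of equations $E(\bar x,\bar y)$ **enforces $R$ up to level $l$** if:

1. For every solution $(\bar a,\bar b)$ in any group and every $r\in R$, we have $r(\bar a)\in Z_l(\langle\bar a\rangle)$.
2. If $\Lambda=\langle\bar a\rangle\in\mathcal K$ and $R$ vanishes at $\bar a$, then $E(\bar a,\bar y)$ has a solution in an overgroup of $\Lambda$ that belongs to $\mathcal K$.

We will enforce every c.e. set up to level $0$. It is essential that $\Lambda$ in (2) need not be recursively presented, because we will apply the result to groups built from those of Lemma 3.3.

### 4.1. Enforcing equations modulo the second centre

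**Proposition 4.2.** *Every c.e. set $R\subseteq F(\bar x)$ can be enforced up to level $2$.*

We encode a computation by affine maps on residue classes, as in the modular machines of Aanderaa and Cohen [1], and make it reversible by recording its history [3]. Two copies of the generating tuple travel along the computation. One is conjugated by the relators, letter by letter, and the copies are compared after each relator. We keep them far apart while the conjugator is long. This is what keeps the resulting group in $\mathcal K$.

*Proof.* **The computation.** We may assume $R\ne\emptyset$. Enumerate it computably as $r_1,r_2,\dots$, allowing repetitions.

We use a deterministic machine with finitely many states and two initially empty stacks; such machines simulate Turing machines. The instruction $\iota$ to be executed is indexed by the state and the two top symbols, where "empty" counts as a top symbol. It specifies the next state, and it pushes, pops or leaves each stack. It also outputs a letter $\ell_\iota\in\{1\}\cup\{x_j^{\pm1}\}_j$ and a number $\mu_\iota\in\{-1,0,1\}$.

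The machine runs forever, in rounds. Each round begins in a state check that is not visited at other times. In round $i$ the machine computes $r_i$ and outputs its letters in order, each with $\mu=1$. It then outputs the pair $(\ell,\mu)=(1,-1)$ exactly $|r_i|$ times. All other steps output $(1,0)$.

Let $\iota_n$ be the instruction executed at time $n\ge0$, and put
$$g_n=\ell_{\iota_0}\cdots\ell_{\iota_{n-1}},\qquad d_n=\mu_{\iota_0}+\dots+\mu_{\iota_{n-1}}.$$
These satisfy:

- (M1) Modulo the normal closure of $R$, the word $g_n$ equals a word of length at most $d_n$.
- (M2) At the check times, $d_n=0$ and $g_n$ runs through $1,\ r_1,\ r_1r_2,\dots$.

Choose $m\ge2$ so that the stack symbols and the instructions can be numbered by digits in $\{1,\dots,m-1\}$. Let $A_n,B_n$ be the stack contents at time $n$, read in base $m$ with the top symbol as the last digit. Put $h_0=0$ and $h_{n+1}=mh_n+\iota_n$, so that $h_n$ has exactly $n$ digits. For $\varepsilon\in\{0,1\}$ define the trajectory
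$$c_{\varepsilon,n}=(\varepsilon d_n,A_n,B_n,h_n)\in\mathbb Z^4 .$$

Let $\Omega=\mathbb Z[1/m]^4$. Let $\Delta\cong BS(1,m)^4$ be the finitely presented group of permutations of $\Omega$ generated by the translations $t_v$ and the four dilations that multiply one coordinate by $m$. The dilations generate the stabilizer of $0$.

Each instruction $\iota$ defines elements $\delta_{\varepsilon,\iota}\in\Delta$. They add $\varepsilon\mu_\iota$ to the first coordinate. They act on each stack coordinate by $v\mapsto mv+s$, $v\mapsto(v-s)/m$ or the identity, according as $\iota$ pushes $s$, pops $s$ or leaves that stack. They act on the last coordinate by $v\mapsto mv+\iota$. Thus
$$c_{\varepsilon,0}=0,\qquad c_{\varepsilon,n+1}=c_{\varepsilon,n}\,\delta_{\varepsilon,\iota_n}.$$

The last digit of $h_n$ determines the current state. Hence the residue of $c_{\varepsilon,n}$ modulo $m$ determines $\iota_n$, and whether $n$ is a check time. Call $v\in\{0,\dots,m-1\}^4$ *used* if it is the residue of some $c_{\varepsilon,n}$, and write $\iota(v)=\iota_n$. Call $v$ a *check residue* if in addition $n$ is a check time.

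**The equations.** The variables are $\bar x$, finitely many generators of $\Delta$, four variables $\rho_1,\dots,\rho_4$, and two tuples $\bar\kappa_0,\bar\kappa_1$ of the same length as $\bar x$. Let $e_1,\dots,e_4$ be the standard basis of $\mathbb Z^4$. The phrase "$p$ is null on $v$" abbreviates the equations saying that $t_vpt_v^{-1}$ commutes with all $x_j$ and all $\rho_i$. The system $E$ says:

- (E1) The defining relations of $\Delta$ hold, and the four dilations commute with $\bar x$.
- (E2) Each $\rho_i$ commutes with all $t_{me_j}$, and $\rho_it_{me_i}^{-1}$ commutes with $\bar x$.
- (E3) Each $\kappa_{\varepsilon,j}x_j^{-1}$ commutes with $\bar x$.
- (E4) For every used $v$ and all $\varepsilon,j$, the element
$$(\delta\kappa_{\varepsilon,j}\delta^{-1})(\lambda\kappa_{\varepsilon,j}\lambda^{-1})^{-1}$$
is null on $v$, where $\delta=\delta_{\varepsilon,\iota(v)}$ and $\lambda=\big(\ell_{\iota(v)}(\bar\kappa_\varepsilon)\big)^\varepsilon$.
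- (E5) For every check residue $v$ and every $j$, the element $\kappa_{1,j}\kappa_{0,j}^{-1}$ is null on $v$.

**Claim 1.** In every solution of $E$, each $r_i(\bar x)$ lies in $Z_2(L)$, where $L=\langle\bar x\rangle$.

Let $C$ be the centralizer of $L$. Say that an element $p$ *has value $g\in L$ at $v\in\Omega$* if $t_vpt_v^{-1}\in Cg$. Values at a given point respect products and inverses, and they are unique modulo $Z(L)$. We need two further rules.

First, if $\delta\in\Delta$ and $\delta p\delta^{-1}$ has value $g$ at $v$, then $p$ has value $g$ at $v\delta$. Indeed, $t_v\delta t_{v\delta}^{-1}$ fixes $0$, so it lies in $C$ by (E1).

Second, if $p$ is null on $v$, then $p$ has value $1$ at every point of $v+m\mathbb Z^4$. Indeed, (E2) gives
$$(g^{t_{mz}})^{\rho_i}=g^{t_{m(z+e_i)}}\qquad(g\in L,\ z\in\mathbb Z^4).$$
So every $L^{t_{mz}}$ lies in $\langle L,\rho_1,\dots,\rho_4\rangle$, and this group is centralized by $t_vpt_v^{-1}$.

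We now show by induction that $\kappa_{\varepsilon,j}$ has value $g_n^\varepsilon x_jg_n^{-\varepsilon}$ at $c_{\varepsilon,n}$, for all $j$. The case $n=0$ is (E3). Assume the statement for $n$, and apply (E4) to the residue of $c_{\varepsilon,n}$. At this point $\lambda\kappa_{\varepsilon,j}\lambda^{-1}$ has value $g_{n+1}^\varepsilon x_jg_{n+1}^{-\varepsilon}$. By the second rule, so does $\delta\kappa_{\varepsilon,j}\delta^{-1}$. The first rule gives the statement for $n+1$.

At a check time we have $c_{0,n}=c_{1,n}$. Then (E5) gives $g_nx_jg_n^{-1}x_j^{-1}\in Z(L)$ for all $j$, that is, $g_n\in Z_2(L)$. Claim 1 follows from (M2).

**A solution.** Let $\Lambda=\langle\bar a\rangle\in\mathcal K$, and suppose $R$ vanishes at $\bar a$. From now on we evaluate the words $g_n$ at $\bar a$.

Let $\rho_i$ be the permutation of $\Omega$ that translates $m\mathbb Z^4$ by $me_i$ and fixes all other points. Put $\Delta^+=\langle\Delta,\rho_1,\dots,\rho_4\rangle$. In $\Lambda\operatorname{Wr}_\Omega\Delta^+$ define functions by
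$$x_j(0)=a_j,\qquad \kappa_{\varepsilon,j}(c_{\varepsilon,n})=g_n^\varepsilon a_jg_n^{-\varepsilon},$$
with value $1$ at all other points. The tuple $\bar x$ has the type of $\bar a$, and (E1)–(E3) are immediate.

A function that is trivial on $v+m\mathbb Z^4$ is null on $v$. So (E5) follows from (M2). For (E4), let $\omega\in v+m\mathbb Z^4$. If $\omega=c_{\varepsilon,n}$, then both $\delta\kappa_{\varepsilon,j}\delta^{-1}$ and $\lambda\kappa_{\varepsilon,j}\lambda^{-1}$ take the value $g_{n+1}^\varepsilon a_jg_{n+1}^{-\varepsilon}$ at $\omega$.

If $\omega$ is not on the $\varepsilon$-trajectory, then neither is $\omega\delta$, and both functions take the value $1$. To see this, suppose $\omega\delta=c_{\varepsilon,n}$. The last digit of $h_n$ is then $\iota(v)$. Hence $n\ge1$ and $\iota_{n-1}=\iota(v)$, which forces $\omega=c_{\varepsilon,n-1}$.

It remains to show that this solution generates a group in $\mathcal K$.

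**Claim 2.** $\Delta^+\in\mathcal K$.

The translations and the $\Delta$-conjugates of the $\rho_i$ generate a normal subgroup with abelian quotient. It suffices to show that any finitely many of these generators generate a virtually abelian group.

Each conjugate of $\rho_i$ translates one coset of a lattice $\prod_jm^{n_j}\mathbb Z$ within itself and fixes everything else. For large $N$, partition $\Omega$ into the finitely many cosets of $m^N\mathbb Z^4$ in $m^{-N}\mathbb Z^4$, together with the complement of $m^{-N}\mathbb Z^4$. The given generators permute these pieces and act on each piece as a translation. The subgroup preserving every piece has finite index and is abelian. This proves Claim 2.

**Claim 3.** The functions $\bar x,\bar\kappa_0,\bar\kappa_1$ satisfy the hypothesis of Lemma 2.1 for $\Delta^+$.

Fix a finite $D\subseteq\Delta^+$. Every element of $\Delta^+$ is pieced together from finitely many elements of $\Delta$. So there is a constant $M$ such that
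$$|u'_i|\le M(|u_i|+1)\qquad(\omega\in\Omega,\quad u,u'\in\omega D,\quad i\le4).\tag{4.1}$$
Since $h_n$ has exactly $n$ digits, there is then a constant $M'$ such that $|n-n'|\le M'$ whenever $c_{1,n},c_{1,n'}\in\omega D$. Consider the tuple of values of our functions on $\omega D$.

**Case 1.** Some point of $\omega D$ has first coordinate $0$. By (4.1), $d_n\le M$ whenever $c_{1,n}\in\omega D$. By (M1), the corresponding $g_n$ lie in the ball of radius $M$ in $\Lambda$. The functions $\bar x$ and $\bar\kappa_0$ take only finitely many values. So all entries of the tuple lie in a finite set independent of $\omega$.

**Case 2.** No point of $\omega D$ has first coordinate $0$. Then $\bar x$ and $\bar\kappa_0$ are trivial on $\omega D$. If $\omega D$ contains no $c_{1,n}$, the whole tuple is trivial. Otherwise fix one such $n$ and conjugate the tuple by $g_n$, which preserves its type. Every entry becomes either $1$ or
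$$(g_n^{-1}g_{n'})\,a_j\,(g_n^{-1}g_{n'})^{-1}\quad\text{with }|n-n'|\le M'.$$
Since $g_n^{-1}g_{n'}$ has length at most $M'$, the entries again lie in a fixed finite set.

Thus only finitely many types occur, which proves Claim 3. By Lemma 2.1 and Claim 2, the solution generates a group in $\mathcal K$. ∎

### 4.2. Removing the centre

We use the infinite repetition trick familiar from binate groups [4]. Consider the equations
$$y_i=x_iy_i^\tau,\qquad[x_i,y_j^\tau]=1,\qquad[\tau,\sigma]=\tau\qquad(\text{all }i,j).\tag{4.2}$$
For every word $w$ they imply $w(\bar y)=w(\bar x)w(\bar y)^\tau$, and hence
$$w(\bar x)=[w(\bar y)^{-1},\tau].\tag{4.3}$$

**Lemma 4.3.** *If $\Lambda=\langle\bar a\rangle\in\mathcal K$, then (4.2) has a solution generating a group $\Lambda^*\in\mathcal K$ in which both $\bar x$ and $\bar y$ have the type of $\bar a$.*

*Proof.* Let $\tau:v\mapsto v+1$ and $\sigma:v\mapsto2v$ act on $\Omega=\mathbb Z[1/2]$. Then $\tau^\sigma=\tau^2$. In $\Lambda\operatorname{Wr}_\Omega\langle\tau,\sigma\rangle$, let $x_i$ equal $a_i$ at $0$ and let $y_i$ equal $a_i$ on $\mathbb N_0$, both being trivial elsewhere. Then (4.2) holds. These functions take finitely many values, so Lemma 2.1 applies. ∎

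**Theorem 4.4.** *Every c.e. set $R\subseteq F(\bar x)$ can be enforced up to level $0$.*

*Proof.* By Proposition 4.2, it suffices to show that if all c.e. sets can be enforced up to level $l+1$, then they can all be enforced up to level $l$.

Given $R$, enforce $\{r(\bar y):r\in R\}\subseteq F(\bar x,\bar y,\tau,\sigma)$ up to level $l+1$, and add the equations (4.2). In any solution, (4.3) puts $r(\bar x)$ in $Z_l(\langle\bar x,\bar y,\tau,\sigma\rangle)$, and hence in $Z_l(\langle\bar x\rangle)$. Condition (2) of Definition 4.1 follows by first passing from $\Lambda$ to $\Lambda^*$. ∎

We also need to enforce implications. Let $\bar x$ and $\bar v$ be disjoint tuples of variables. Let $\mathcal I$ be a set of pairs $(U,w)$, where $U\subseteq F(\bar v)$ is finite and $w\in F(\bar x)$. We say that $(\bar a,\bar c)$ **respects** $\mathcal I$ if $w(\bar a)=1$ whenever $(U,w)\in\mathcal I$ and $U$ vanishes at $\bar c$.

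**Lemma 4.5.** *For every c.e. set $\mathcal I$ there is a system $E_{\mathcal I}$, whose variables include $\bar x$ and $\bar v$, such that:*

1. *In every solution, $(\bar x,\bar v)$ respects $\mathcal I$.*
2. *If $\langle\bar a\rangle,\langle\bar c\rangle\in\mathcal K$ and $(\bar a,\bar c)$ respects $\mathcal I$, then $E_{\mathcal I}$ has a solution in a member of $\mathcal K$ in which $\bar x$ has the type of $\bar a$ and $\bar v$ has the type of $\bar c$.*

*Proof.* For $U=\{u_1,\dots,u_s\}$ put
$$\tau_U=[\tau,\sigma^{u_1(\bar v)},\dots,\sigma^{u_s(\bar v)}].$$
Consider the c.e. set of equations consisting of (4.2) and $[w(\bar y),\tau_U]=1$ for all $(U,w)\in\mathcal I$. Let $E_{\mathcal I}$ enforce it up to level $0$.

If $(U,w)\in\mathcal I$ and $U$ vanishes at $\bar v$ in a solution, then $\tau_U=\tau$. So $w(\bar x)=1$ by (4.3). This proves (1).

For (2), put $\Lambda=\langle\bar a\rangle$. Work in the restricted regular wreath product $\Lambda^*\wr\langle\bar c\rangle\in\mathcal K$, with $\Lambda^*$ identified with the coordinate at $1$ and $\bar v=\bar c$. Let $(U,w)\in\mathcal I$. If $U$ vanishes at $\bar c$, then $w(\bar y)=1$. Otherwise take the first $i$ with $u_i(\bar c)\ne1$. The commutator preceding that step equals $\tau$, and $\sigma^{u_i(\bar c)}$ lies in another coordinate, so $\tau_U=1$. Thus all the equations hold, and this tuple extends to a solution of $E_{\mathcal I}$ in a member of $\mathcal K$. ∎

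### 4.3. Generically embeddable groups

*Proof of Theorem B.* By Lemma 2.4, both (1) and (2) are equivalent to $\Lambda$ being isolated in $\mathcal K$. By Lemma 2.5, they imply (3). It remains to show that a group $\Lambda=\langle\bar a\rangle\in\mathcal K$ with hyperarithmetic word problem is isolated in $\mathcal K$.

Enumerate $F(\bar x)$ computably as $w_1,w_2,\dots$. The characteristic function of $\{i:w_i(\bar a)=1\}$ is hyperarithmetic, so its singleton is $\Sigma^1_1$. Apply (F4), and code $(\varepsilon,n)\in2\times\mathbb N$ by $2n-1+\varepsilon$. We obtain a computable tree $T$ that has a branch, and whose branches $\xi$ all satisfy
$$\xi(i)\text{ is even}\iff w_i(\bar a)=1.\tag{4.4}$$

Let $\bar v$ be a pair of new variables. For every $f\in\mathbb N^n$, every $i\le n$ and every certificate $U\subseteq F(\bar v)$ for $f$:

- put $(U,w_i)$ into $\mathcal I$ if $\nu(i)$ is even for all $\nu\in T[f]$;
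- put $U\cup\{w_i\}$ into $\mathcal W$ if $\nu(i)$ is odd for all $\nu\in T[f]$.

Both $\mathcal I$ and $\mathcal W$ are c.e. Regard the members of $\mathcal W$ as sets of words in all the variables of $E_{\mathcal I}$. Let $\Sigma$ be the union of $E_{\mathcal I}$ and the system that Theorem 3.1 gives for $\mathcal W$ and $H=\mathbb Z$. We show that $\Sigma$ isolates $\Lambda$.

**Claim 1.** $\Sigma$ is solvable in $\mathcal K$.

Fix a branch $\xi$ of $T$. Lemma 3.3 with $H=\mathbb Z$ gives a pair $\bar c$ with $\langle\bar c\rangle\in\mathcal K$ and $\gamma_{\bar c}\ge\xi$. If a certificate for $f\in\mathbb N^n$ vanishes at $\bar c$, then $\xi|_n\in T[f]$ by (3.1). By (4.4), $(\bar a,\bar c)$ therefore respects $\mathcal I$ and avoids $\mathcal W$. Both conditions depend only on the separate types of $\bar a$ and $\bar c$. So Lemma 4.5(2), followed by Theorem 3.1(2), gives a solution in a member of $\mathcal K$.

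**Claim 2.** If $\bar a'$ and $\bar c'$ are the values of $\bar x$ and $\bar v$ in a solution of $\Sigma$ in a member of $\mathcal K$, then $\bar a'$ has the type of $\bar a$.

By (A1) and (A2), the function $\gamma=\gamma_{\bar c'}$ is finite-valued. Fix $i$. By König's lemma there is $n\ge i$ such that, for every $\nu\in T[\gamma|_n]$, the entry $\nu(i)$ has the parity prescribed by (4.4). Otherwise $T$ would have a branch violating (4.4).

By (3.1), some certificate $U$ for $\gamma|_n$ vanishes at $\bar c'$. If $w_i(\bar a)=1$, then $(U,w_i)\in\mathcal I$, so $w_i(\bar a')=1$. If $w_i(\bar a)\ne1$, then $U\cup\{w_i\}\in\mathcal W$, so $w_i(\bar a')\ne1$. This proves Claim 2 and the theorem. ∎

**Remark 4.6.** By Theorem B, Kharlampovich's group [13] embeds into comeager many amenable groups. In the space of all groups, the set of groups containing it is meager, since its word problem is unsolvable [7, 9].

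## 5. Questions

The girth function is useful only in the absence of free subgroups, so our method does not decide the following.

**Question 5.1.** Is there a comeager isomorphism class among countable sofic groups?

Theorems A and C cover periodic classes, but Section 4 uses elements of infinite order.

**Question 5.2.** Does Theorem B hold for every admissible class?

In the space of all groups, a countable group is generically embeddable exactly when its finitely generated subgroups are [7]. The proof rests on HNN extensions, which do not preserve amenability.

**Problem 5.3.** Describe the countable groups that embed into comeager many amenable groups.
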